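\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cc}{\mathfrak c}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\vp}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\sign}{sign}
\newcommand{\step}[1]{\smallskip\par\noindent\textsc{#1.}}

\title{Prime $C(K)$-spaces of arbitrarily large density}
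\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lindenstrauss proved in 1967 that $\ell^\infty$ is prime, that is, isomorphic to each of its
infinite dimensional complemented subspaces. Is any other non-separable Banach space prime? We show
in ZFC that there are prime spaces of arbitrarily large density, and that they can be taken of the
form $C(K)$. Our examples are indecomposable. Thus the generalized continuum hypothesis can be
removed from the theorem of Koszmider, Shelah and \'Swi\k{e}tek that the densities of indecomposable
spaces are unbounded. We also obtain spaces of arbitrarily large density on which every operator is
a strictly singular perturbation of a multiple of the identity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All Banach spaces below are real, and operators are bounded and linear. The density of a space is
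the least cardinality of a dense subset. An infinite dimensional Banach space $X$ is \emph{prime} if
each of its infinite dimensional complemented subspaces is isomorphic to $X$. It is
\emph{indecomposable} if each of its complemented subspaces has finite dimension or finite
codimension. Pe\l czy\'nski~\cite{P} showed that $c_0$ and $\ell^p$, $1\le p<\infty$, are prime, and
Lindenstrauss~\cite{L} added $\ell^\infty$ to the list. We ask whether this last example is isolated.

\begin{prob}\label{prob:1}
Is there a non-separable prime Banach space other than $\ell^\infty$? Is there a prime $C(K)$-space
other than $c_0$ and $\ell^\infty$?
\end{prob}

Lindenstrauss' theorem is the origin of the factorization theory of $\ell^\infty$-sums, for which
Lechner, Motakis, M\"uller and Schlumprecht~\cite{LMMS} gave a general framework. This theory has
produced many non-separable \emph{primary} spaces, that is, spaces isomorphic to at least one summand
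in each of their decompositions. We refer to Acuaviva~\cite{A} and to the catalogue of Acuaviva and
Kania~\cite{AK} for recent results. It cannot produce a new prime space, because every infinite
$\ell^\infty$-sum contains a complemented copy of $\ell^\infty$. Sums in the sense of $\ell^p$ or
$c_0$ are excluded for the same reason.

Gowers and Maurey~\cite{GM} found prime spaces of another kind. Their separable shift space is prime
because it is indecomposable and isomorphic to its hyperplanes. This links Problem~\ref{prob:1} to
the search for large indecomposable spaces. Hereditarily indecomposable spaces can be
non-separable~\cite{AT}, but they embed into $\ell^\infty$ (see~\cite{PY}). Indecomposable
$C(K)$-spaces of density $\cc=2^{\aleph_0}$ were constructed in 2004 by Koszmider~\cite{K04} and
Plebanek~\cite{Pl}, and a larger one was obtained by forcing in~\cite{K13}. In 2018 Koszmider, Shelah
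and \'Swi\k{e}tek~\cite{KSS} proved that under the generalized continuum hypothesis there are
indecomposable $C(K)$-spaces of arbitrarily large density. Their work leaves open the following

\begin{prob}\label{prob:2}
Can one prove in ZFC that there are indecomposable Banach spaces of arbitrarily large density?
\end{prob}

None of these $C(K)$-spaces is prime, since none is isomorphic to its hyperplanes. To our knowledge,
no example as in Problem~\ref{prob:1} has appeared in the literature, even under additional axioms.

Our first main result, Theorem~\ref{T:prime}, answers both problems. \emph{For every cardinal there
is, in ZFC, a compact connected space $K$ such that $C(K)$ is prime, indecomposable, and of density
larger than that cardinal.} The second, Theorem~\ref{T:scalar}, gives spaces of the same densities on
which every operator is a multiple of the identity plus a strictly singular operator. The earlier
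spaces with this property that we know of, such as those in~\cite{AT,ALT}, have density at most $\cc$.

We construct a subalgebra $A$ of $L^\infty([0,1]^\Lambda)$ that is invariant under a shift $U$ of the
coordinates. Up to weakly compact perturbations, the operators on $A$ are series $\sum_k a_kU^k$ with
$a_k\in A$. A homotopy shows that these series include no non-trivial idempotent. The prime space is
the ideal of functions vanishing on one half of an orbit of $U$, and $U$ maps this ideal onto a
hyperplane of itself.

Several ideas come from earlier work. Adding sums of disjoint sequences, and controlling them by
Rosenthal's lemma and almost disjoint families, goes back to Haydon~\cite{H} and is central
in~\cite{K04,Pl}. Trees of ladders and stationary sets are the tools of Shelah's black box
constructions of rigid Boolean algebras and modules~\cite{S86,CG}. The idea of letting a generator
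depend additively on two ladders is taken from the multidimensional black boxes of~\cite{S07,GHS}.
The use of a shift, together with the absence of non-trivial idempotents in $\ell^1(\Z)$, is due to
Gowers and Maurey~\cite{GM}. We need none of the results of these papers. The main new step is the
symmetrization argument in Proposition~\ref{prop:main}, which removes the need to guess an operator
in advance.

\section{Preliminaries}

We collect here the standard facts on which the proofs rely.

\subsection{Review of operators on $C(K)$-spaces}\label{S:CK}

A sequence of functions $(e_n)$ is \emph{disjoint} if $e_me_n=0$ for $m\ne n$. The following theorem
is due to Grothendieck and Pe\l czy\'nski; see~\cite[Chapter~VI]{DU} and~\cite[Chapter~5]{AlK}. The
case of an ideal follows from that of $C(K)$ by adjoining a unit.

\begin{thm}\label{T:wc}
Let $J$ be a closed ideal of some $C(K)$, and let $W$ be an operator from $J$ into a Banach space.
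The following are equivalent:
\begin{enumerate}[(i)]
\item $W$ is weakly compact;
\item $W$ is strictly singular;
\item $\|We_n\|\to0$ for every bounded disjoint sequence $(e_n)$ in $J$.
\end{enumerate}
Such an operator maps weakly compact sets to compact sets.
\end{thm}

Let $\mu$ be a probability measure. Then $L^\infty(\mu)$ is an injective Banach space and a Dedekind
complete lattice. Every operator $T\colon C(K)\to L^\infty(\mu)$ is a difference $T^+-T^-$ of
positive operators, and it has a modulus $|T|$, which satisfies $|Tf|\le|T|(|f|)$ and
$\||T|\|=\|T\|$; see~\cite{AB}. By the Dunford--Pettis property of $L^\infty(\mu)$,
\begin{equation}\label{eq:DP}
  \lim_n\int\rho_nz_n\,d\mu=0
\end{equation}
whenever $(\rho_n)$ is weakly null in $L^1(\mu)$ and $\{z_n:n\in\N\}$ is relatively weakly compact in
$L^\infty(\mu)$.

\subsection{Infinite combinatorics}\label{S:comb}

We use Rosenthal's lemma~\cite{R} in the following form.

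\begin{lem}\label{L:Ros}
Let $(c_{n,m})_{n,m\in\N}$ be non-negative numbers with $\sup_n\sum_mc_{n,m}<\infty$, and let
$\eta>0$. Every infinite subset of $\N$ contains an infinite set $M$ such that
$\sum_{m\in M\setminus\{n\}}c_{n,m}<\eta$ for all $n\in M$.
\end{lem}

A family of infinite subsets of $\N$ is \emph{almost disjoint} if any two of its members have finite
intersection. There are such families of cardinality $\cc$.

From now on we fix an infinite cardinal $\kappa$ with
\begin{equation}\label{eq:kappa}
  \kappa^{\cc}=\kappa,\qquad\text{and we put}\qquad\lambda=\kappa^+.
\end{equation}
One may take $\kappa=2^\theta$ for any cardinal $\theta\ge\cc$, so $\lambda$ can be arbitrarily
large. Note that $\lambda$ is regular, $\lambda^{\aleph_0}=\lambda$ and $2^\cc\le\kappa$. We write
$\delta^{<\omega}$ for the set of finite sequences of ordinals less than $\delta$. We need three
facts, all of which can be found in~\cite[Chapter~II]{Ku} or~\cite[Chapters~8 and~9]{J}.
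\begin{enumerate}[(C1)]
\item The set of ordinals below $\lambda$ of cofinality $\omega$ contains $\lambda$ pairwise disjoint
stationary subsets of $\lambda$.
\item If $E\subset\lambda$ is stationary and $\Phi\colon\lambda^{<\omega}\to\lambda$, then there are
arbitrarily large $\delta\in E$ such that $\Phi$ maps $\delta^{<\omega}$ into $\delta$.
\item ($\Delta$-system lemma.) If $(S_\xi)_{\xi<\lambda}$ are sets of cardinality at most $\cc$, then
there are a set $R$ and a set of $\lambda$ indices such that $S_\xi\cap S_{\xi'}=R$ for any two
distinct indices $\xi,\xi'$ in it.
\end{enumerate}

\section{The algebra $A$ and statement of the main results}

\subsection{Coordinates}

Fix a family $\cI$ of $\cc$ partial functions from $\N$ to $\{1,2,3\}$ such that
\begin{enumerate}[(I1)]
\item the sets $\dom i$, $i\in\cI$, are infinite, and $\dom i\cap\dom i'$ is finite for $i\ne i'$;
\item every function $\N\to\{1,2,3\}$ extends uncountably many $i\in\cI$.
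\end{enumerate}
To obtain $\cI$, index the functions $\N\to\{1,2,3\}$, each repeated $\cc$ times, by the members of
an almost disjoint family, and restrict each function to its index.

Fix pairwise disjoint sets $N_s\subset\lambda$, $s\in\lambda^{<\omega}$, each of cardinality
$\lambda$. A \emph{ladder} is a strictly increasing sequence $\nu=(\xi_1,\xi_1',\xi_2,\xi_2',\dots)$
such that
\[
  \xi_n,\xi_n'\in N_{(\xi_1,\xi_1',\dots,\xi_{n-1},\xi_{n-1}')},\qquad n\in\N.
\]
Each of $\xi_n$, $\xi_n'$ determines $n$ and all the preceding pairs. Hence two distinct ladders have
only finitely many terms in common. Our set of coordinates is the disjoint union
\[
  \Lambda=(\omega_1\times\Z)\sqcup(\lambda\times\cI)\sqcup
  \{(\nu,n):\nu\text{ a ladder},\ n\in\N\}.
\]
The \emph{height} of $(\zeta,k)\in\omega_1\times\Z$ is $0$, that of $(\xi,i)$ is $\xi$, and that of
$(\nu,n)$ is $\sup\nu$. Let $\Lambda_\beta$ be the set of coordinates of height less than $\beta$.
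Then $|\Lambda|=\lambda$, and $|\Lambda_\beta|\le\kappa$ for $\beta<\lambda$.

We equip $\Omega=[0,1]^\Lambda$ with the product $\sigma$-algebra and the product $\mu$ of the
Lebesgue measures, and we put $Z=L^\infty(\mu)$. Equalities, inequalities and series of functions are
understood almost everywhere, unless norm convergence is mentioned. The coordinate functions are
denoted by $x_\alpha$, $\alpha\in\Lambda$. For $S\subset\Lambda$, let $Z_S$ consist of the elements
of $Z$ that have a representative depending only on the coordinates in $S$. Every $z\in Z$ lies in
$Z_S$ for some countable $S$, so $|Z|=\lambda$.

A permutation $\sigma$ of $\Lambda$ induces an isometric automorphism of $Z$, again denoted by
$\sigma$, with $\sigma x_\alpha=x_{\sigma(\alpha)}$. The \emph{shift} $U$ is induced by the
permutation that sends $(\zeta,k)\in\omega_1\times\Z$ to $(\zeta,k+1)$ and fixes all other
coordinates. The functions $U^kz$, $k\in\Z$, are the \emph{translates} of $z$. For $G\subset Z$, let
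$\langle G\rangle$ be the set of all $F(z_1,\dots,z_m)$, where $F\colon\R^m\to\R$ is continuous and
the $z_r$ are translates of elements of $G$. This is a subalgebra and sublattice of $Z$ which
contains the constants and is invariant under $U^{\pm1}$.

\subsection{Generators}

Fix continuous functions $v_1,v_2,v_3$ from $[0,1]$ \emph{onto} $[-1,1]$ with
\begin{equation}\label{eq:v}
  v_1+v_2+v_3=1.
\end{equation}
For example, let $(v_1,v_2,v_3)$ interpolate linearly between $(-1,1,1)$, $(1,-1,1)$ and $(1,1,-1)$.
For a ladder $\nu=(\xi_1,\xi_1',\dots)$, $i\in\cI$ and $n\in\dom i$, put
\begin{equation}\label{eq:phi}
  \varphi_{\nu,i,n}=v_{i(n)}(x_{(\nu,n)})+x_{(\xi_n,i)}-x_{(\xi_n',i)}.
\end{equation}
This function is fixed by $U$ and has norm at most $2$. It can be made to vanish by changing only the
coordinate $(\nu,n)$, and also by changing only the other two coordinates.

A \emph{task} is a disjoint sequence $\tau=(e_n)$ in the unit ball of $Z$. There are $\lambda$ tasks.
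By (C1) we can assign to them pairwise disjoint stationary sets $E_\tau\subset\lambda$ consisting of
ordinals of cofinality $\omega$.

\begin{defin}\label{D:A}
We define the \emph{generators of height $\delta$} by recursion on $\delta<\lambda$. Once those of
height less than $\beta$ are known, we put
\[
  D_\beta=\big\langle\{x_\alpha:\alpha\in\Lambda_\beta\}\cup
  \{\text{generators of height less than }\beta\}\big\rangle.
\]
Suppose that $\delta\in E_\tau$, where $\tau=(e_n)$, and that there is $\beta<\delta$ with
$e_n\in D_\beta$ for all $n$. Then the generators of height $\delta$ are the functions
\begin{equation}\label{eq:gen}
  f_{\nu,i}=\sum_{n\in\dom i}e_n\varphi_{\nu,i,n},
\end{equation}
where $i\in\cI$ and $\nu$ is a ladder with $\sup\nu=\delta$. For all other $\delta$ there are no
generators of height $\delta$. We regard generators as indexed by the pairs $(\nu,i)$.

Let $D=\bigcup_{\beta<\lambda}D_\beta$, and let $A$ be the norm closure of $D$ in $Z$.
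\end{defin}

By induction $D_\beta\subset Z_{\Lambda_\beta}$. All generators of a given height come from the same
task. The space $A$ is a closed unital subalgebra of $Z$, and hence a $C(K)$-space. It contains
$C(\Omega)$, it has density $\lambda$, and $UA=A$. We denote by $\cB$ the closure, in the operator
norm on $A$, of the algebra of finite sums
\[
  \sum_{|k|\le N}a_kU^k\colon f\mapsto\sum_{|k|\le N}a_k\cdot U^kf,\qquad a_k\in A.
\]

Characters of $C(\Omega)$ extend to characters of $A$. So we may fix a character $\chi$ of $A$ with
$\chi(x_{(0,0)})=1$, where $(0,0)\in\omega_1\times\Z$, and $\chi(x_\alpha)=0$ for all other $\alpha$.
We consider the closed ideal
\begin{equation}\label{eq:X}
  X=\{f\in A:\chi(U^mf)=0\text{ for all }m\ge1\}.
\end{equation}
For $n\in\N\subset\omega_1$ and $k\in\Z$, let $\rho_{n,k}=\sqrt3\,(2x_{(n,k)}-1)$. We also consider
the closed subspace
\begin{equation}\label{eq:Y}
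  Y=\Big\{f\in A:\int f\rho_{n,0}\,d\mu=0\text{ for all }n\in\N\Big\}.
\end{equation}
The following two theorems hold for every $\lambda$ as in~\eqref{eq:kappa}.

\begin{thm}\label{T:prime}
The space $X$ has density $\lambda$ and the following properties.
\begin{enumerate}[(a)]
\item For every operator $T\colon X\to X$ there is a unique $L_T\in\cB$ such that
$T-L_T|_X\colon X\to A$ is weakly compact. The map $T\mapsto L_T$ is a unital algebra homomorphism.
\item $X$ is indecomposable.
\item $U$ maps $X$ isometrically onto a hyperplane of $X$.
\item $X$ is prime, and it is isomorphic to $C(K)$ for a compact connected Hausdorff space $K$.
\end{enumerate}
\end{thm}

\begin{thm}\label{T:scalar}
The space $Y$ has density $\lambda$. Every operator on $Y$ has the form $c\,\Id+S$, where $c\in\R$,
the operator $S$ is strictly singular and weakly compact, and $S^2$ is compact.
\end{thm}

\section{Elimination of generators}

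In this section we show that the tails of the series~\eqref{eq:gen} can be removed without increasing
norms. We deduce that $A$ contains few functions of any given countable set of coordinates, and that
$\cB$ has no non-trivial idempotents.

\begin{defin}\label{D:closed}
A generator $f_{\nu,i}$, where $\nu=(\xi_1,\xi_1',\dots)$, is \emph{attached} to $S\subset\Lambda$ if,
for infinitely many $n\in\dom i$, the set $S$ contains $(\nu,n)$ and at least one of $(\xi_n,i)$,
$(\xi_n',i)$. The set $S$ is \emph{closed} if it is a union of orbits of the shift and $Z_S$ contains
every generator attached to $S$. For closed $S$ we put
\[
  D(S)=\big\langle\{x_\alpha:\alpha\in S\}\cup\{\text{generators attached to }S\}\big\rangle
  \subset D\cap Z_S.
\]
\end{defin}

\begin{lem}\label{L:countable}
Only countably many generators are attached to a countable set. Every countable subset of $\Lambda$
is contained in a countable closed set $S$, and $D(S)$ is separable for every such $S$.
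\end{lem}

\begin{proof}
Say that $f_{\nu,i}$ touches $S$ if $S$ contains a coordinate of the form $(\nu,n)$ and a coordinate
of the form $(\xi,i)$. These two coordinates determine $(\nu,i)$. So only countably many generators
touch a countable set, and they include those attached to it. This gives the first and the last
assertion.

Given a countable set, add to it the orbits of its elements and, for each generator $f$ touching it,
a countable set $S'$ with $f\in Z_{S'}$. Repeating this $\omega$ times produces a countable closed set.
\end{proof}

For a generator $g=f_{\nu,i}$ as in~\eqref{eq:gen}, $N\in\N$ and $0\le t\le1$, put
\[
  g^{N,t}=\sum_{n\in\dom i,\ n<N}e_n\varphi_{\nu,i,n}
  +t\sum_{n\in\dom i,\ n\ge N}e_n\varphi_{\nu,i,n}.
\]
This is a norm continuous path in $D$ with $g^{N,1}=g$. The function $g^{N,0}$ can be expressed by
coordinate functions and by translates of generators of smaller height than $g$.

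\begin{lem}\label{L:tails}
Let $g_1,\dots,g_m$ be distinct generators of the same height $\delta$, none of which is attached to
$S\subset\Lambda$. Let $S'=S\cup\Lambda_\beta\cup H$, where $\beta<\delta$ and $H$ is finite. There
is $N\in\N$ with the following property. If $k_0\in\N$ and
$\bar g^t=(U^kg_r^{N,t})_{|k|\le k_0,\,r\le m}$, then
\[
  \|F(\bar g^t,\bar z)\|\le\|F(\bar g^1,\bar z)\|,\qquad0\le t\le1,
\]
for every finite tuple $\bar z$ in $Z_{S'}$ and every continuous real function $F$.
\end{lem}

\begin{proof}
Let $g_r=f_{\nu_r,i_r}$, and let $(e_n)$ be the task from which these generators come. By enlarging
$\beta$ we may assume that $e_n\in D_\beta$ for all $n$. For $n\in\dom i_r$ write
$\varphi_{r,n}=\varphi_{\nu_r,i_r,n}$, and let $C_{r,n}$ be the set of the three coordinates that
occur in~\eqref{eq:phi}.

The sets $C_{r,n}$ and $C_{r',n'}$ are disjoint if $n\ne n'$. If $r\ne r'$, then $C_{r,n}$ meets
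$C_{r',n}$ for only finitely many $n$. This follows from (I1) when $i_r\ne i_{r'}$, and otherwise from
the fact that distinct ladders have finitely many common terms. Moreover, only finitely many of the
sets $C_{r,n}$ meet $\Lambda_\beta\cup H$, so no $g_r$ is attached to $S'$. We can therefore choose
$N$ such that, for $n\ge N$, each $C_{r,n}$ is disjoint from all the other triples, and either its
coordinate $(\nu_r,n)$ or both of its other coordinates lie outside $S'$.

Let $\Theta$ be the union of the sets $C_{r,n}\setminus S'$ with $n\ge N$. Write the points of
$\Omega$ as $(x,y)$, where $x\in[0,1]^{\Lambda\setminus\Theta}$ and $y\in[0,1]^\Theta$. Choose
representatives of $\bar z$ and of all $U^ke_n$ that depend only on $x$, such that for each $k$ and
$x$ at most one of the numbers $U^ke_n(x)$ is non-zero. Then
\[
  U^kg_r(x,y)=\sum_{n\in\dom i_r}U^ke_n(x)\,\varphi_{r,n}(x,y)
\]
is continuous in $y$ for each $x$. Let $c=\|F(\bar g^1,\bar z)\|$. By Fubini's theorem and continuity,
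for almost every $x$,
\begin{equation}\label{eq:all-y}
  \big|F\big(\bar g^1(x,y),\bar z(x)\big)\big|\le c\qquad\text{for \emph{all} }y.
\end{equation}

Fix such an $x$. For $n\ge N$, the range of $y\mapsto\varphi_{r,n}(x,y)$ is an interval containing
$0$, and these functions depend on disjoint sets of coordinates. For $n<N$ they do not depend on $y$.
Hence for each $y$ there is $y'$ such that $\varphi_{r,n}(x,y')=t\varphi_{r,n}(x,y)$ for all $r$ and
all $n\in\dom i_r$ with $n\ge N$. Then $\bar g^t(x,y)=\bar g^1(x,y')$, and~\eqref{eq:all-y} finishes
the proof.
\end{proof}

\begin{prop}\label{P:elim}
Let $S$ be closed and $a_1,\dots,a_m\in D$. There are $b_1,\dots,b_m\in D(S)$ such that
\[
  \Big\|z_0+\sum_{r=1}^mb_rz_r\Big\|\le\Big\|z_0+\sum_{r=1}^ma_rz_r\Big\|
  \qquad\text{for all }z_0,\dots,z_m\in Z_S.
\]
\end{prop}

\begin{proof}
Express the $a_r$ as continuous functions of finitely many coordinate functions and translates of
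generators. Suppose that some of these generators are not attached to $S$, and let $\delta$ be the
largest of their heights. Apart from the translates of the unattached generators of height $\delta$,
all the arguments lie in $Z_{S\cup\Lambda_\beta\cup H}$ for some $\beta<\delta$ and some finite $H$.

By Lemma~\ref{L:tails} we may replace each unattached generator $g$ of height $\delta$ by $g^{N,0}$
without increasing any of the norms $\|z_0+\sum_ra_rz_r\|$. The new functions have expressions in
which all unattached generators have height less than $\delta$. Since there is no infinite decreasing
sequence of ordinals, after finitely many steps only attached generators remain.

Finally, replace each coordinate function $x_\alpha$ with $\alpha\notin S$ by $0$. By Fubini's theorem
and continuity in these coordinates, this does not increase the norms either.
\end{proof}

\begin{cor}\label{C:local}
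Let $z\in Z$. For all but countably many $\zeta<\omega_1$ the following holds. If $\mu(V)>0$ and $V$
depends only on the coordinates in $\{\zeta\}\times\Z$, then
\[
  \dist(z,A)\le\|1_V(z-a)\|\qquad\text{for all }a\in A.
\]
\end{cor}

\begin{proof}
Let $S$ be countable and closed with $z\in Z_S$, and let $(\zeta,0)\notin S$. The set
$S_1=S\cup(\{\zeta\}\times\Z)$ has the same attached generators as $S$, so it is closed. We may assume
that $a\in D$, and then by Proposition~\ref{P:elim} that $a\in D(S_1)$. Thus $a$ is a continuous
function of elements of $D(S)$ and of finitely many $x_{(\zeta,k)}$. By Fubini's theorem, freezing the
coordinates in $\{\zeta\}\times\Z$ at a suitable point of $V$ gives $b\in D(S)$ with
$\|z-b\|\le\|1_V(z-a)\|$.
\end{proof}

\begin{notation}\label{N:test}
Fix a disjoint sequence of continuous functions $w_n\colon[0,1]\to[-1,1]$ such that $w_n(0)=0$ and
$w_n$ takes each of the values $-1,0,1$ on an interval of positive length. For $0<\zeta<\omega_1$ put
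\[
  t_n^\zeta=w_n(x_{(\zeta,0)}).
\]
Then $(t_n^\zeta)_n$ is a disjoint sequence in the unit ball of $X\cap D$. For each $n$, the
translates $U^kt_n^\zeta=w_n(x_{(\zeta,k)})$, $k\in\Z$, are independent random variables.
\end{notation}

\begin{lem}\label{L:norm}
For a finite sum $L=\sum_ka_kU^k\in\cB$ we have $\|L\|=\big\|\sum_k|a_k|\big\|$. If $L\in\cB$ and
$L|_X$ is weakly compact, then $L=0$.
\end{lem}

\begin{proof}
The inequality $\|L\|\le\|\sum_k|a_k|\|$ is clear. Suppose that the $a_k$ do not depend on the
coordinates in $\{\zeta\}\times\Z$. The finitely many relevant translates of $t_n^\zeta$ are then
independent of $(a_k)$, and they take every pattern of values $\pm1$ with positive probability. Hence
$\|Lt_n^\zeta\|=\|\sum_k|a_k|\|$, which proves the formula.

By approximation, for every $L\in\cB$ there is $\zeta>0$ such that $\|Lt_n^\zeta\|=\|L\|$ for all $n$.
The second assertion now follows from Theorem~\ref{T:wc}.
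\end{proof}

\begin{prop}\label{P:idem}
The only idempotents in $\cB$ are $0$ and $\Id$.
\end{prop}

\begin{proof}
Call $L\in\cB$ \emph{almost idempotent} if $\|L^2-L\|<1/4$. In that case $\|L\|<\|L\|^2+1/4$, so
$\|L\|\ne1/2$. Likewise $\|\Id-L\|\ne1/2$. Call an almost idempotent \emph{trivial} if $\|L\|<1/2$ or
$\|\Id-L\|<1/2$. By the intermediate value theorem, triviality is preserved along continuous paths of
almost idempotents.

It suffices to prove that every almost idempotent finite sum $L=\sum_ka_kU^k$ with $a_k\in D$ is
trivial. Indeed, an idempotent $P$ is a limit of such sums. So $\|P\|\le1/2$ or $\|\Id-P\|\le1/2$,
which forces $P=0$ or $P=\Id$. By Lemma~\ref{L:norm},
\begin{equation}\label{eq:defect}
  \|L^2-L\|=\Big\|\sum_m\Big|\sum_ka_k\,U^k(a_{m-k})-a_m\Big|\Big\|.
\end{equation}

\step{Step 1}
Express the $a_k$ by coordinate functions and translates of generators. Suppose that some generator
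occurs, and let $g_1,\dots,g_l$ be those of the largest height $\delta$. The right-hand side
of~\eqref{eq:defect} has the form $\|F(\bar g^1,\bar z)\|$ of Lemma~\ref{L:tails}, with
$S=\emptyset$. Take $N$ from that lemma, and define $L_t$ by substituting $U^kg_r^{N,t}$ for
$U^kg_r$ in all the coefficients. Then
\[
  \|L_t^2-L_t\|=\|F(\bar g^t,\bar z)\|\le\|L^2-L\|.
\]
So $(L_t)$ is a continuous path of almost idempotents with $L_1=L$, and the coefficients of $L_0$
involve only generators of height less than $\delta$. After finitely many such steps we may assume
that all $a_k$ belong to $C(\Omega)$.

\step{Step 2}
For $0\le t\le1$, the map $a\mapsto a(t\,\cdot)$ is a contractive algebra and lattice homomorphism of
$C(\Omega)$ that commutes with $U$. By~\eqref{eq:defect}, applying these maps to the coefficients
gives another continuous path of almost idempotents. So we may assume that the $a_k$ are constants.
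Then $L$ belongs to the convolution algebra $\ell^1(\Z)$, which is isometrically contained in $\cB$.

\step{Step 3}
Let $Q=L^2-L$, and let $\widehat L$ be the Fourier transform of $L$. On the line
$\operatorname{Re}z=1/2$ we have $|z^2-z|\ge1/4$. The range of $\widehat L$ is connected and misses
this line. Replacing $L$ by $\Id-L$ if necessary, we may assume that
$\operatorname{Re}\widehat L<1/2$. Then $1-2\widehat L$ is the principal square root of
$1+4\widehat Q$. Therefore $\Id-2L=\sum_{m\ge0}\binom{1/2}{m}(4Q)^m$, and
\[
  2\|L\|\le1-\sqrt{1-4\|Q\|}<1.\qedhere
\]
\end{proof}

\section{Reduction to weighted shifts}

We now study operators $T\colon A\to Z$. The next definition describes the behavior that we want to
exclude.

\begin{defin}\label{D:escape}
Let $T\colon A\to Z$ be an operator and $\vp>0$. Let $(e_n)$ be a disjoint sequence in the unit ball of
$D$, and let $(V_n)$ be sets of positive measure. We call $(e_n,V_n)$ an \emph{$\vp$-escaping
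sequence} for $T$ if, for every $n$,
\begin{enumerate}[(i)]
\item $|Te_n|\ge\vp$ on $V_n$;
\item $U^ke_n=0$ on $V_n$ whenever $|k|\le n$.
\end{enumerate}
\end{defin}

Both conditions are preserved if we pass to a subsequence, or if we shrink the $V_n$. Shrinking
always means passing to subsets of positive measure. The following proposition is the central step
of the paper.

\begin{prop}\label{prop:main}
Let $(e_n,V_n)$ be an $\vp$-escaping sequence for $T\colon A\to Z$. There are $\varphi_n\in D$ with
$\|\varphi_n\|\le2$ such that $f=\sum_ne_n\varphi_n$ belongs to $A$ and
\[
  \dist(Tf,A)\ge\vp/20.
\]
\end{prop}

\begin{proof}
Put $\eta=\vp/20$. We call $f=\sum_ne_n\varphi_n$ an \emph{admissible sum} if $\varphi_n\in D$,
$\|\varphi_n\|\le2$ and $f\in A$. Since $\varphi_n=0$ is allowed, we are free to pass to subsequences.

\step{Step 1: Thinning out}
We claim that, after passing to a subsequence and shrinking the $V_n$, we may assume the following.
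\begin{enumerate}[(a)]
\item $Tf=\sum_nT(e_n\varphi_n)$ for every admissible sum $f=\sum_ne_n\varphi_n$.
\item For every such sum and every $n$ we have $|Tf-T(e_n\varphi_n)|\le\eta$ on $V_n$.
\item For each $k\in\Z$ there is $N$ such that $U^ke_m=0$ on $V_n$ for all $m,n\ge N$.
\end{enumerate}

Let $u_m=|T|(|e_m|)$. Then $\sum_mu_m\le\|T\|$ and $|T(e_m\varphi_m)|\le2u_m$, so the series in (a)
converges absolutely almost everywhere. Suppose that (a) fails along every member $M$ of an
uncountable almost disjoint family. Choose admissible sums $f_M=\sum_{n\in M}e_n\varphi_n^M$ with
\[
  \Delta_M=Tf_M-\sum_{n\in M}T(e_n\varphi_n^M)\ne0.
\]
Deleting finitely many terms from $f_M$ does not change $\Delta_M$. Given finitely many sets $M$, we
may thus assume that the corresponding sums have no index in common. Summing over these $M$ gives
\[
  \sum_M|\Delta_M|\le|T|\Big(\sum_M|f_M|\Big)+2\sum_mu_m\le4\|T\|.
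\]
Integration shows that only countably many $\Delta_M$ are non-zero. This contradiction allows us to
assume (a).

The map $x\mapsto(u_m(x))_m$ is measurable with values in the separable space $\ell^1$. Shrink $V_n$
so that on $V_n$ this map stays within $\eta/4$ of a fixed non-negative vector $(c_{n,m})_m$ of norm
at most $\|T\|$. By Lemma~\ref{L:Ros}, after passing to a subsequence we have
$\sum_{m\ne n}u_m\le\eta/2$ on $V_n$. Together with (a), this gives (b).

For each $k$ the sequence $(U^ke_m)_m$ is disjoint. Shrink $V_n$ so that, for each $|k|\le n$, at most
one of the functions $1_{V_n}U^ke_m$, $m\in\N$, is non-zero. For fixed $k$, apply Lemma~\ref{L:Ros} to
the zero-one matrix, with rows $n\ge|k|$, that records whether $1_{V_n}U^ke_m\ne0$. Its diagonal
vanishes by Definition~\ref{D:escape}(ii). So every infinite set contains an infinite set $M$ such
that $U^ke_m=0$ on $V_n$ for all $m,n\in M$. A diagonal argument over $k\in\Z$ gives (c).

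\step{Step 2: Choice of a ladder}
Let $\tau$ be the task $(e_n)$. Choose $\beta_0<\lambda$ such that $e_n\in D_{\beta_0}$ and
$Te_n,1_{V_n}\in Z_{\Lambda_{\beta_0}}$ for all $n$. Put
\[
  h_{n,\xi,i}=T(e_nx_{(\xi,i)}),\qquad n\in\N,\ \xi<\lambda,\ i\in\cI.
\]
For each $\xi$ choose an injection $\iota_\xi\colon\cc\to\Lambda$, with range $S_\xi$, such that
$h_{n,\xi,i}\in Z_{S_\xi}$ for all $n$ and $i$.

Let $s\in\lambda^{<\omega}$ and $\beta<\lambda$. We claim that there are $\xi,\xi'\in N_s$ with
$\beta<\xi<\xi'$ and an involution $\sigma$ of $\Lambda$ such that $\sigma$ moves only coordinates in
$(S_\xi\cup S_{\xi'})\setminus\Lambda_\beta$ and
\begin{equation}\label{eq:swap}
  \sigma h_{n,\xi,i}=h_{n,\xi',i}\qquad\text{for all }n\text{ and }i.
\end{equation}
Indeed, by (C3) there are $\lambda$ ordinals $\xi>\beta$ in $N_s$ for which the sets $S_\xi$ intersect
pairwise in a fixed set $R$. Since $|\Lambda_\beta|\le\kappa$, we may also assume that
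$S_\xi\setminus R$ misses $\Lambda_\beta$. For each of these $\xi$ we record two things: the map
$\iota_\xi^{-1}|_R$, and the family in $L^\infty([0,1]^\cc)$ obtained from $(h_{n,\xi,i})_{n,i}$ by
renaming the coordinates through $\iota_\xi$. There are at most $2^\cc\le\kappa$ possible records, so
two ordinals $\xi<\xi'$ have the same one. Let $\sigma$ exchange $\iota_\xi(\gamma)$ and
$\iota_{\xi'}(\gamma)$ for every $\gamma<\cc$, and fix all other coordinates. This is a well defined
involution which fixes $R$ pointwise, and it proves the claim.

Fix such $\xi,\xi',\sigma$ for each pair $(s,\beta)$. As $\lambda$ is regular and $\cc<\lambda$, the
heights of the coordinates in $S_\xi\cup S_{\xi'}$ are bounded below $\lambda$. By (C2) there is
$\delta\in E_\tau$ with $\delta>\beta_0$ such that $\xi'<\delta$ and
$S_\xi\cup S_{\xi'}\subset\Lambda_\delta$ whenever $s\in\delta^{<\omega}$ and $\beta<\delta$.

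Choose $\beta_0<\beta_1<\beta_2<\dots$ with supremum $\delta$. We apply the claim recursively, at
stage $n$ with $s=(\xi_1,\xi_1',\dots,\xi_{n-1},\xi_{n-1}')$ and with $\beta$ equal to the maximum of
$\beta_n$ and the terms of $s$. This yields a ladder $\nu=(\xi_1,\xi_1',\dots)$ with $\sup\nu=\delta$
and involutions $\sigma_n$ that move only coordinates in $\Lambda_\delta\setminus\Lambda_{\beta_n}$.
By~\eqref{eq:swap}, the functions $d_{n,i}=h_{n,\xi_n,i}-h_{n,\xi_n',i}$ satisfy
\begin{equation}\label{eq:odd}
  d_{n,i}\in Z_{\Lambda_\delta}\qquad\text{and}\qquad\sigma_nd_{n,i}=-d_{n,i}.
\end{equation}
Moreover, $\sigma_n$ fixes $Te_n$ and $1_{V_n}$. Let
$D'=\langle D_\delta\cup\{x_\alpha:\alpha\in\Lambda\}\rangle$. Every element of $D'$ lies in
$Z_{\Lambda_\beta\cup H}$ for some $\beta<\delta$ and some finite $H$. Therefore
\begin{equation}\label{eq:fixed}
  \text{for each }b\in D'\text{ we have }\sigma_nb=b\text{ for all large }n.
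\end{equation}

Since $\delta\in E_\tau$ and $\delta>\beta_0$, there are generators of height $\delta$, and all of them
come from the task $\tau$. In particular $f_i=f_{\nu,i}$ is an admissible sum for each $i\in\cI$. We
assume, towards a contradiction, that
\begin{equation}\label{eq:contra}
  \dist(Tf_i,A)<\eta\qquad\text{for all }i\in\cI.
\end{equation}

\step{Step 3: Approximation of $Tf_i$}
Put $p_{n,j}=T\big(e_nv_j(x_{(\nu,n)})\big)$ for $n\in\N$ and $j\in\{1,2,3\}$. Then
\begin{equation}\label{eq:terms}
  T(e_n\varphi_{\nu,i,n})=p_{n,i(n)}+d_{n,i},\qquad n\in\dom i.
\end{equation}
Let $S$ be a countable closed set with $p_{n,j}\in Z_S$ for all $n$ and $j$, and put
$S^*=\Lambda_{\delta+1}\cup S$. Generators of height at most $\delta$ belong to
$Z_{\Lambda_{\delta+1}}$. For a generator of larger height, only finitely many of the coordinates
in~\eqref{eq:phi} lie in $\Lambda_{\delta+1}$. So it is attached to $S^*$ only if it is attached to
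$S$. It follows that $S^*$ is closed.

By (a), \eqref{eq:odd} and~\eqref{eq:terms} we have $Tf_i\in Z_{S^*}$. Hence~\eqref{eq:contra} and
Proposition~\ref{P:elim} give $\dist(Tf_i,D(S^*))<\eta$. Let $(z_r)_{r\in\N}$ list all finite products
of translates of generators attached to $S$, including the empty product. This list is countable by
Lemma~\ref{L:countable}, and it does not depend on $i$. By the Weierstrass theorem,
\[
  \Big\|Tf_i-\sum_rb_{i,r}z_r\Big\|<\eta,
\]
where the sum is finite and each $b_{i,r}$ is a polynomial in coordinate functions and in translates
of generators of height at most $\delta$.

Every generator $g$ of height $\delta$ comes from $\tau$. So by (c), for each $k$ there is $N$ such
that $U^kg$ agrees with $U^kg^{N,0}\in D'$ on all the sets $V_n$ with $n\ge N$. We make these finitely
many replacements in the $b_{i,r}$. For each $i$ we now have $b_{i,r}\in D'$, and
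\begin{equation}\label{eq:approx}
  \Big\|1_{V_n}\Big(Tf_i-\sum_rb_{i,r}z_r\Big)\Big\|\le\eta\qquad\text{for all large }n.
\end{equation}

\step{Step 4: Symmetrization}
Fix $i$ and let $n$ be large. By (b), \eqref{eq:terms} and~\eqref{eq:approx}, on $V_n$ the function
$\sum_rb_{i,r}z_r$ is within $2\eta$ of $p_{n,i(n)}+d_{n,i}$ if $n\in\dom i$, and within $2\eta$ of $0$
otherwise. We apply $\sigma_n$ to this estimate and add the result to the original one. The
automorphism $\sigma_n$ fixes $1_{V_n}$ and, by~\eqref{eq:fixed}, the $b_{i,r}$. The terms $d_{n,i}$
cancel by~\eqref{eq:odd}. Thus, for each $i$ and all large $n$,
\begin{equation}\label{eq:sym}
  \Big\|1_{V_n}\Big(\sum_rb_{i,r}\,(z_r+\sigma_nz_r)-q_{n,i}\Big)\Big\|\le4\eta,
\end{equation}
where
\[
  q_{n,i}=\begin{cases}
    p_{n,i(n)}+\sigma_np_{n,i(n)}&\text{if }n\in\dom i,\\
    0&\text{otherwise.}
  \end{cases}
\]
As $n$, $r$ and $i$ vary, there are only countably many functions $1_{V_n}$, $z_r+\sigma_nz_r$ and
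$q_{n,i}$. They all belong to $Z_{S^{**}}$ for a single countable closed set $S^{**}$. By
Proposition~\ref{P:elim} we may assume in~\eqref{eq:sym} that all $b_{i,r}$ belong to the separable
space $D(S^{**})$.

By~\eqref{eq:v} we have $\sum_{j=1}^3(p_{n,j}+\sigma_np_{n,j})=2Te_n$. So for each $n$ there is
$j(n)\in\{1,2,3\}$ with
\[
  \big\|1_{V_n}\big(p_{n,j(n)}+\sigma_np_{n,j(n)}\big)\big\|\ge2\vp/3.
\]
By (I2), the function $n\mapsto j(n)$ extends uncountably many $i\in\cI$. By separability there are
two of them, $i\ne i'$, such that
\[
  \sum_r\|b_{i,r}-b_{i',r}\|\,\|z_r\|\le\eta.
\]
By (I1) we can choose $n\in\dom i\setminus\dom i'$ so large that~\eqref{eq:sym} holds for both $i$ and
$i'$. Then
\[
  \frac{2\vp}3\le\|1_{V_n}(q_{n,i}-q_{n,i'})\|\le4\eta+4\eta+2\eta=\frac\vp2.
\]
This contradiction shows that~\eqref{eq:contra} is false.
\end{proof}

For the rest of this section, $J$ denotes either $A$ or $X$, and $T\colon A\to Z$ is an operator such
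that
\begin{equation}\label{eq:hyp}
  \dist(Tf_m,A)\to0\quad\text{for every bounded disjoint sequence }(f_m)\text{ in }J.
\end{equation}

\begin{cor}\label{C:noescape}
If~\eqref{eq:hyp} holds and $\vp>0$, then $T$ has no $\vp$-escaping sequence $(e_n,V_n)$ with all
$e_n\in J$.
\end{cor}

\begin{proof}
Suppose that there is one. We claim that for every infinite set $M_0\subset\N$ there is an admissible
sum $f=\sum_{n\in M_0}e_n\varphi_n$ in $J$ with $\dist(Tf,A)\ge\vp/20$.

If $J=A$, this is Proposition~\ref{prop:main}. If $J=X$, apply that proposition along each member $M$
of an uncountable almost disjoint family of subsets of $M_0$, and call the resulting sum $f_M$. For
$M\ne M'$, the product $f_Mf_{M'}$ is a finite sum of multiples of the $e_n$ by elements of $A$, so it
belongs to the ideal $X$. Hence each of the characters $\chi\circ U^m$, $m\ge1$, is non-zero on at
most one $f_M$. Therefore some $f_M$ belongs to $X$, and the claim follows.

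Applying the claim to infinitely many pairwise disjoint sets $M_0$ contradicts~\eqref{eq:hyp}.
\end{proof}

The splitting in Step 1 of the next proof is modeled on the decomposition of an operator into an
atomic and a diffuse part; compare Kalton~\cite{Ka}.

\begin{prop}\label{P:structure}
If~\eqref{eq:hyp} holds, then there is $L\in\cB$ such that $(T-L)|_J$ is weakly compact.
\end{prop}

\begin{proof}
\step{Step 1: Definition of $L$}
Let $T_0\colon A\to Z$ be positive and $k\in\Z$. The set of all $a\ge0$ in $Z$ with $aU^k\le T_0$ is
bounded above by $T_01$ and contains its supremum. We enumerate $\Z$, subtract from $T_0$ the largest
such multiple of the first power of $U$, then do the same with the remainder and the second power,
and so on. Applying this to $T^+$ and $T^-$, we obtain
\[
  T^\pm f=\sum_ka_k^\pm\,U^kf+R^\pm f,\qquad f\in A.
\]
Here $a_k^\pm\ge0$ and $\sum_ka_k^\pm\le T^\pm1$. The operators $R^\pm$ are positive and dominate no
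operator $aU^k$ with $a\ge0$, $a\ne0$. We define operators from $A$ to $Z$ by
\[
  L=\sum_ka_kU^k,\quad\text{where }a_k=a_k^+-a_k^-,\qquad\text{and}\qquad W=T-L=R^+-R^-.
\]
We shall use the following observation.

\smallskip
$(*)$ \emph{Let $k\in\Z$, $\theta>0$ and $\mu(V)>0$. There is $g\in D$ with $0\le g\le1$ such that,
after shrinking $V$, we have $U^kg=1$ and $(R^++R^-)g\le\theta$ on $V$.}
\smallskip

Indeed, $R^+$ does not dominate $\frac\theta41_VU^k$. So there is $f\ge0$ in $A$ such that
$R^+f<\frac\theta41_VU^kf$ on a set of positive measure. By density we may take $f\in D$. Shrink $V$
so that this inequality holds on $V$, and so that $c\le U^kf\le2c$ on $V$ for some $c>0$. Then
$g^+=\min(1,f/c)$ satisfies $U^kg^+=1$ and $R^+g^+\le\theta/2$ on $V$. Shrinking $V$ again, find $g^-$
for $R^-$ in the same way, and put $g=\min(g^+,g^-)$.

\step{Step 2: $W|_J$ is weakly compact}
Otherwise, by Theorem~\ref{T:wc}, there are $\vp>0$ and a disjoint sequence $(e_n)$ in $J$ with
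$0\le e_n\le1$ and $\|We_n\|>3\vp$. We may assume that $e_n\in J\cap D$. For if $d\in D$ and
$\|d-e_n\|\le\theta$, then $(d-\theta)^+$ lies between $0$ and $e_n$, so it belongs to $J\cap D$, and
it is within $2\theta$ of $e_n$.

Choose sets $V_n$ of positive measure and integers $k_n\ge n$ such that
\[
  |We_n|\ge3\vp\qquad\text{and}\qquad\sum_{|k|>k_n}|a_k|\le\vp\qquad\text{on }V_n.
\]
Fix $n$ and apply $(*)$ successively for all $|k|\le k_n$. After shrinking $V_n$, we get $g_k\in D$
with $0\le g_k\le1$ such that $U^kg_k=1$ and $\sum_{|k|\le k_n}(R^++R^-)g_k\le\vp$ on $V_n$. Put
\[
  e_n'=e_n\prod_{|k|\le k_n}(1-g_k)\in J\cap D.
\]
On $V_n$ we have $U^ke_n'=0$ for $|k|\le k_n$, and hence $|Le_n'|\le\vp$. Since
$0\le e_n-e_n'\le\sum_kg_k$, we also have $|We_n'|\ge2\vp$ on $V_n$. Thus $(e_n',V_n)$ is an
$\vp$-escaping sequence for $T$, contrary to Corollary~\ref{C:noescape}.

\step{Step 3: The series $\sum_k|a_k|$ converges in norm}
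Otherwise there is $\vp>0$ such that $\|\sum_{|k|>n}|a_k|\|>4\vp$ for all $n$. Choose sets $V_n$ of
positive measure and integers $k_n>n$ such that each $a_k$ with $|k|\le k_n$ has constant sign on
$V_n$, and
\[
  \sum_{n<|k|\le k_n}|a_k|\ge3\vp,\qquad\sum_{|k|>k_n}|a_k|\le\vp\qquad\text{on }V_n.
\]
Choose $0<\zeta<\omega_1$ such that no $V_n$ depends on the coordinates in $\{\zeta\}\times\Z$, and let
$t_n=t_n^\zeta$ be as in Notation~\ref{N:test}. By independence we can shrink $V_n$ so that, on $V_n$,
\[
  U^kt_n=0\quad\text{for }|k|\le n,\qquad U^kt_n=\sign a_k\quad\text{for }n<|k|\le k_n.
\]
Then $Lt_n\ge2\vp$ on $V_n$. By Step 2 we have $\|Wt_n\|\to0$. So a tail of $(t_n,V_n)$ is an
$\vp$-escaping sequence for $T$, again contrary to Corollary~\ref{C:noescape}.

\step{Step 4: Each $a_k$ belongs to $A$}
Choose $\zeta>0$ as in Corollary~\ref{C:local} for $z=a_k$, and let $t_n=t_n^\zeta$. For $n\ge|k|$, let
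$V_n$ be the set where $U^kt_n=1$ and $U^lt_n=0$ for all $l\ne k$ with $|l|\le n$. It has positive
measure and depends only on the coordinates in $\{\zeta\}\times\Z$. Therefore
\[
  \dist(a_k,A)\le\|1_{V_n}(a_k-Lt_n)\|+\dist(Lt_n,A)
  \le\Big\|\sum_{|l|>n}|a_l|\Big\|+\|Wt_n\|+\dist(Tt_n,A).
\]
The right-hand side tends to $0$ by Step 3, Step 2 and~\eqref{eq:hyp}. So $a_k\in A$, and by Step 3 we
conclude that $L\in\cB$.
\end{proof}

\section{Proof of Theorem~\ref{T:prime} and Theorem~\ref{T:scalar}}

\begin{proof}[Proof of Theorem~\ref{T:prime}]
The space $X$ contains the functions $x_\alpha$, $\alpha\in\lambda\times\cI$, which are at mutual
distance $1$. So it has density $\lambda$.

(a) Let $T$ be an operator on $X$. Since $Z$ is injective, $T$ extends to an operator from $A$ to $Z$.
The extension satisfies~\eqref{eq:hyp} with $J=X$, so Proposition~\ref{P:structure} provides $L_T$.
It is unique by Lemma~\ref{L:norm}, and therefore $T\mapsto L_T$ is linear and unital. For operators
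$T_1,T_2$ on $X$ we have, on $X$,
\[
  T_1T_2-L_{T_1}L_{T_2}=(T_1-L_{T_1})T_2+L_{T_1}(T_2-L_{T_2}).
\]
The right-hand side is weakly compact, so $L_{T_1T_2}=L_{T_1}L_{T_2}$.

(b) Let $P$ be a projection on $X$. By (a) and Proposition~\ref{P:idem}, either $L_P=0$ or $L_P=\Id$.
Thus one of the projections $P$ and $\Id-P$ is weakly compact. By Theorem~\ref{T:wc} it is strictly
singular, and so it has finite rank.

(c) By~\eqref{eq:X} we have
\[
  UX=\{f\in A:\chi(U^mf)=0\text{ for all }m\ge0\}=X\cap\ker\chi.
\]
The function $x_{(0,0)}$ belongs to $X$, since $\chi(U^mx_{(0,0)})=\chi(x_{(0,m)})=0$ for $m\ge1$. As
$\chi(x_{(0,0)})=1$, the subspace $UX$ has codimension one in $X$.

(d) By (c), $U^mX$ is a subspace of codimension $m$ in $X$ that is isometric to $X$. Any two closed
subspaces of the same finite codimension are isomorphic. So every closed subspace of finite
codimension in $X$ is isomorphic to $X$, and $X$ is prime by (b).

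It also follows from (c) that $X$ is isomorphic to $X\oplus\R$, and hence to $X+\R1$. This is a closed
unital subalgebra of $A$, so it is of the form $C(K)$. Multiplication by an idempotent function in $A$
is an idempotent of $\cB$. Therefore $K$ is connected by Proposition~\ref{P:idem}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:scalar}]
The functions $\rho_{n,k}$ are independent, symmetric, uniformly bounded and orthonormal. By
Khintchine's inequality for such variables, $(\rho_{n,0})_n$ is equivalent in $L^1(\mu)$ to the unit
vector basis of $\ell^2$. Since $C(\Omega)\subset A$, the space $L^1(\mu)$ embeds isometrically into
$A^*$. The closed span of $(\rho_{n,0})_n$ is reflexive, hence weak$^*$ closed in $A^*$, and hence
equal to $Y^\perp$. So $A/Y$ is isomorphic to $\ell^2$. In particular, $Y$ has density $\lambda$. By
Theorem~\ref{T:wc}, applied to the quotient map, $\dist(f_m,Y)\to0$ for every bounded disjoint sequence
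$(f_m)$ in $A$.

Let $T$ be an operator on $Y$, and extend it to $T\colon A\to Z$. Then
$\dist(Tf,A)\le\|T\|\dist(f,Y)$ for $f\in A$, so~\eqref{eq:hyp} holds with $J=A$. By
Proposition~\ref{P:structure} and its proof,
\[
  T=\sum_la_lU^l+W,
\]
where $\sum_l|a_l|$ converges in norm and $W\colon A\to Z$ is weakly compact.

Fix $k\in\Z$ and a polynomial $g$ in finitely many coordinate functions. If $k=0$, assume in addition
that $\int g\,d\mu=0$. By independence, $g\rho_{n,k}\in Y$ for all large $n$. Since $TY\subset Y$, for
these $n$ we have
\[
  0=\int\rho_{n,0}\,T(g\rho_{n,k})\,d\mu
  =\sum_l\int a_l\,(U^lg)\,\rho_{n,k+l}\,\rho_{n,0}\,d\mu+\int\rho_{n,0}\,W(g\rho_{n,k})\,d\mu.
\]
Let $n\to\infty$. The last integral tends to $0$ by~\eqref{eq:DP}. For fixed $l$, the functions
$\rho_{n,k+l}\,\rho_{n,0}$, $n\in\N$, are independent, identically distributed and bounded. They
converge weakly in $L^2(\mu)$ to their mean, which is $1$ if $l=-k$ and $0$ otherwise. As the series
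over $l$ converges uniformly in $n$, we obtain
\[
  \int a_{-k}\,U^{-k}g\,d\mu=0.
\]
The polynomials are dense in $L^1(\mu)$. Hence $a_l=0$ for $l\ne0$, and $a_0$ is a constant $c$.

Thus $S=T|_Y-c\,\Id$ is an operator on $Y$ which coincides with $W|_Y$. By Theorem~\ref{T:wc} it is
weakly compact and strictly singular, and it maps weakly compact sets to compact sets. Therefore $S^2$
is compact.
\end{proof}

\section{Final remarks and open questions}

The factorization method discussed in the introduction leads to primary spaces through a dichotomy:
the identity factors through $T$ or through $\Id-T$, for every operator $T$. The space $\ell^\infty$
satisfies this dichotomy. Our prime spaces do not.

\begin{remark}
Let $\alpha\in\lambda\times\cI$, and let $T$ be multiplication by $x_\alpha$ on $X$. Since
$Ux_\alpha=x_\alpha$, the element $L_T$ is central in $\cB$. If $\Id=T_1TT_2$ on $X$, then
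Theorem~\ref{T:prime}(a) gives $1=x_\alpha\cdot L_{T_1}L_{T_2}1$. This is impossible, because
$x_\alpha$ is not bounded away from zero. The same argument applies to $\Id-T$.
\end{remark}

Like the shift space of Gowers and Maurey, the space $X$ is prime because it has few projections,
whereas $\ell^\infty$ has many. Our construction does not answer the following

\begin{question}
Is there a non-separable prime Banach space, other than $\ell^\infty$, that is isomorphic to its
square?
\end{question}

The counting argument in Step 2 of Proposition~\ref{prop:main} requires $\lambda>2^\cc$, and the
smallest density that we obtain is $(2^\cc)^+$.

\begin{question}
Is there in ZFC a prime $C(K)$-space of density $\cc$ that is not isomorphic to $\ell^\infty$?
\end{question}

\end{document}
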